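\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\bM}{\overline M}
\numberwithin{equation}{section}

\title[Uniqueness of the toral black holes]{Uniqueness of the toral black holes\\ and extension of boundary Killing fields\\ in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every Poincar\'e--Einstein metric on $\R^2\times T^2$ whose conformal infinity is a flat torus is a toral anti-de Sitter black hole. No symmetry, curvature bound or non-degeneracy is assumed. Every other filling of a flat three-torus has positive Euler characteristic. This follows from an extension theorem in dimension four. Consider a parallel unit vector field of a boundary metric of non-negative scalar curvature, whose dual cohomology class extends to the filling. We show that it extends to a Killing field if and only if the Euler characteristic of the filling vanishes, and that the filling is then static. The proof writes the Euler characteristic as the integral of a non-negative function, built from the Weyl tensor, the Fefferman--Graham function and a harmonic $1$-form.
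\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $M$ be the interior of a compact connected four-manifold $\bM$ with connected boundary. A metric $g$ on $M$ is Poincar\'e--Einstein if $\Ric(g)=-3g$ and if $x^2g$ extends to a smooth metric on $\bM$ for a defining function $x$ of $\partial M$. We ask whether $g$ inherits the continuous symmetries of its conformal infinity.

A positive answer under the sole hypothesis $\pi_1(\bM,\partial M)=0$ was stated in every dimension in \cite[Th.~5.4]{An2}. Delay \cite{De} has recently disproved that statement in dimension nine. He also pointed out that the gap in its proof does not depend on the dimension. This leaves open the extension statement on which Anderson, Chru\'sciel and Delay \cite{ACD} based their study of the three manifolds
$$
\R^2\times T^2,\qquad S^1\times\R^3,\qquad \R^2\times S^2 .
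$$
We prove it on the first manifold for all flat boundary metrics. On the second we prove it for the circle factor of all product boundary metrics of non-negative curvature.

The model metrics on $\R^2\times T^2$ are the following \cite{Le,HM,An1}. For $r_h>0$, the metric
\begin{equation}\label{bh}
F\,d\tau^2+\frac{dr^2}F+r^2(dw_1^2+dw_2^2),\qquad F(r)=r^2-\frac{r_h^3}r,\qquad r\ge r_h,
\end{equation}
with $\tau$ of period $4\pi/(3r_h)$, is a complete Einstein metric on $\R^2\times\R^2$. A \emph{toral black hole} is its quotient by a group of translations of $(\tau,w_1,w_2)$ which projects isomorphically onto a lattice of the $(w_1,w_2)$-plane. These metrics are also the Riemannian Horowitz--Myers solitons. A flat torus $\R^3/\Lambda$ bounds one of them for each primitive vector $\pm\sigma\in\Lambda$, the $\tau$-circle being $\sigma$.

\begin{theorem}\label{thm:toral}
Let $(M^4,g)$ be a Poincar\'e--Einstein manifold whose conformal infinity is the class of a flat metric on $T^3$. Then $\chi(M)\ge0$, with equality if and only if $(M,g)$ is a toral black hole. In particular, the toral black holes are the only Poincar\'e--Einstein metrics on $\R^2\times T^2$ with such a conformal infinity.
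\end{theorem}

Thus the Dirichlet problem at infinity on $\R^2\times T^2$ has exactly one solution, up to isometry, for each flat boundary metric. The main step is a topological criterion for extension.

\begin{theorem}\label{thm:ext}
Let $(M^4,g)$ be a Poincar\'e--Einstein manifold, and let $\gamma$ be a representative of its conformal infinity with non-negative scalar curvature. Let $X_0$ be a parallel unit vector field of $\gamma$. Assume that the class of its dual $1$-form lies in the image of $H^1(\bM;\R)\to H^1(\partial M;\R)$. Then $\chi(M)\ge0$, and the following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\chi(M)=0$;
\item $X_0$ extends to a Killing field of $g$;
\item $X_0$ extends to a nowhere vanishing, hypersurface-orthogonal Killing field of $g$.
\end{enumerate}
\end{theorem}

Here an extension is a vector field which is continuous on $\bM$ and equal to $X_0$ on $\partial M$. The orbits of $X_0$ need not be closed.

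\begin{corollary}\label{cor:static}
Let $h_0$ be a metric of non-negative curvature on $S^2$, and let $\beta>0$. Every Poincar\'e--Einstein metric on $S^1\times\R^3$ with conformal infinity $[d\tau^2\oplus h_0]$, $\tau\in\R/\beta\mathbb Z$, is a warped product $V^2d\tau^2+\hat g$, with $V>0$ and $\hat g$ independent of $\tau$.
\end{corollary}

Apart from the rigidity of hyperbolic space, the extension theorems known to us rest on an analytic hypothesis. Killing fields extend if $g$ is non-degenerate, for instance non-positively curved \cite{Lee}. They also extend if $\pi_1(\bM,\partial M)=0$ and they preserve the undetermined term of the Fefferman--Graham expansion \cite{AH}; see the discussion in \cite{De}. The uniqueness theorems of G.~Li \cite{Li} and of Chang, Yang and Zhang \cite{CYZ} for homogeneous conformal infinities go through non-positive curvature. For flat tori, the closest results concern metrics which are assumed to be static. Galloway, Surya and Woolgar \cite{GSW} characterised the Horowitz--Myers soliton under a convexity condition at infinity, and Harvie and Wang \cite{HW} proved a uniqueness theorem for static black holes with toroidal infinity. In theorem \ref{thm:toral} no Killing field is given in advance.

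\medskip\noindent\emph{Strategy of the proof.} There are five steps.
\begin{enumerate}[label=\arabic*.]
\item \emph{A candidate lapse} (section \ref{sec:fg}). The lapse $V$ of a static metric satisfies $\Delta\log V=3$. This equation can be solved on any Poincar\'e--Einstein manifold \cite{FG2}. The sign of the boundary curvature gives $|\nabla\log V|<1$.
\item \emph{A candidate time} (section \ref{sec:form}). We extend the $1$-form dual to $X_0$ to a harmonic form $\alpha$. The candidate Killing field is $V^2\alpha^\sharp$.
\item \emph{A divergence identity} (section \ref{sec:div}). We add to the Gauss--Bonnet integrand the divergence of an explicit vector field with no flux at infinity. The result is a sum of two squares, which contain all the curvature terms, and of a remainder $Q$.
\item \emph{Positivity} (section \ref{sec:pos}). The bound of step 1 implies that $Q\ge0$ at every point.
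\item \emph{Rigidity} (section \ref{sec:rigid}). If $\chi(M)=0$, then $Q=0$ and $V^2\alpha^\sharp$ is Killing. On a flat torus this applies to two directions, which determines the metric.
\end{enumerate}
Section \ref{sec:remarks} discusses the Lorentzian consequences and the case of $\R^2\times S^2$, which we do not settle.

The Gauss--Bonnet formula we use is that of Anderson \cite{An0}, in the form given by Chang, Qing and Yang \cite{CQY}. The gradient bound is a version of a theorem of Case and Chang \cite{CC}, see also \cite{CG}; we include a proof by their continuity method. The first term of our vector field is modelled on the conformal mass of Ashtekar and Magnon \cite{AM}. The use of a harmonic $1$-form and of its level sets is in the spirit of Stern's formula \cite{St}.

\section{Notation and conventions}\label{sec:notation}

\emph{Conventions.} We write $\div=\tr\nabla$ and $\Delta=\tr\nabla^2$; these signs are opposite to those of \cite{De}. Vectors and $1$-forms, and likewise symmetric tensors and endomorphisms, are identified by $g$. A dot denotes the scalar product. In an orthonormal frame $R_{abab}$ is a sectional curvature, and $|W|^2=W_{abcd}W^{abcd}$ for the Weyl tensor. Since $g$ is Einstein, $\nabla^aW_{abcd}=0$.

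\emph{The boundary.} Until section \ref{sec:rigid} we assume the hypotheses of theorem \ref{thm:ext}. Let $d\tau$ be the $1$-form dual to $X_0$. Locally $\gamma=d\tau^2\oplus h_0$, and we denote by $\kappa\ge0$ the Gauss curvature of $h_0$. Let $x$ be the geodesic defining function of $\gamma$, extended to a smooth positive function on $M$. Near $\partial M$ we have \cite{FG1}
\begin{equation}\label{exp}
g=x^{-2}(dx^2+\gamma_x),\qquad \gamma_x=\gamma+x^2\gamma_2+x^3\gamma_3+O(x^4),
\end{equation}
where $-\gamma_2$ is the Schouten tensor of $\gamma$ and $\tr_\gamma\gamma_3=0$. Here
$$
\gamma_2=\tfrac\kappa2(d\tau^2-h_0),\qquad \tr_\gamma\gamma_2=-\tfrac\kappa2 .
$$
The outward unit normal of the level sets of $x$ is $\nu=-x\partial_x$, and
\begin{equation}\label{lap}
\Delta=(x\partial_x)^2-3x\partial_x+\big(-\tfrac\kappa2x^2+O(x^4)\big)x\partial_x+x^2\Delta_{\gamma_x}.
\end{equation}

\emph{Linear theory.} We use two standard facts. Here $C^{k,a}_\delta=x^\delta C^{k,a}(M,g)$ denotes the weighted H\"older space.
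\begin{enumerate}[label=(L\arabic*)]
\item For every $\psi\in x^4C^\infty(\bM)$ there is $f\in x^3C^\infty(\bM)$ with $\Delta f=\psi$ \cite{MM,GZ}.
\item For $\epsilon\ge0$ and $-\epsilon<\delta<3+\epsilon$, the operator $\Delta-\epsilon(3+\epsilon)$ is an isomorphism from $C^{2,a}_\delta$ onto $C^{0,a}_\delta$ \cite{GL,Lee}.
\end{enumerate}

\emph{Main notation.}
\begin{center}
\begin{tabular}{lll}
$v$, $V$, $X$ & $\Delta v=3$, $V=\exp v$, $X=\nabla v$ & \S\ref{sec:fg}\\
$y$, $T$ & $1-|X|^2$, $\nabla^2v+X\otimes X-g$ & \S\ref{sec:fg}\\
$\alpha$, $e$, $\vartheta$ & harmonic form, $\alpha/|\alpha|$, $V|\alpha|$ & \S\ref{sec:form}\\
$A$, $H$ & second fundamental form of $e^\perp$, its trace & \S\ref{sec:form}\\
$Z$, $\varphi$ & components of $X$ & \S\ref{sec:form}\\
$\xi$, $\eta$ & components of $-\nabla\log\vartheta$ & \S\ref{sec:form}\\
$S$, $m$, $s$ & components of $T+y\,e\otimes e$ & \S\ref{sec:form}\\
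$E$, $B$ & electric and magnetic parts of $W$ & \S\ref{sec:div}
\end{tabular}
\end{center}

\section{The Fefferman--Graham function}\label{sec:fg}

By \eqref{lap}, $\Delta(-\log x+\frac\kappa4x^2)=3+O(x^4)$. Hence (L1) gives a function $v$ with $v+\log x\in C^\infty(\bM)$ and
\begin{equation}\label{v}
\Delta v=3,\qquad v=-\log x+\tfrac\kappa4x^2+v_3x^3+O(x^4),
\end{equation}
where $v_3\in C^\infty(\partial M)$. Put
$$
V:=\exp v,\qquad X:=\nabla v,\qquad y:=1-|X|^2,\qquad T:=\nabla^2v+X\otimes X-g .
$$
Then $y\in C^\infty(\bM)$, and
\begin{equation}\label{y}
y=\kappa x^2+6v_3x^3+O(x^4),\qquad \tr T=-y,\qquad \nabla y=-2T(X)-2yX .
\end{equation}
The metric $\bar g:=V^{-2}g$ is smooth on $\bM$. It equals $dx^2+\gamma$ up to order two at the boundary, which is therefore totally geodesic.

\begin{lemma}\label{lem:gb}
We have $\div\big(T(X)\big)=|T|^2-y^2$, and
\begin{equation}\label{gb}
4\pi^2\chi(M)=\int_M\Big(\tfrac18|W|^2-|T|^2+y^2\Big),
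\end{equation}
the integral being absolutely convergent.
\end{lemma}
\begin{proof}
We have $|g-X\otimes X|^2=3+y^2$ and $-2T(X,X)=X\cdot\nabla y+2y(1-y)$. Therefore
\begin{equation}\label{hess}
|\nabla^2v|^2=|T|^2+2(\tr T+y)+X\cdot\nabla y+3-y^2 .
\end{equation}
Bochner's formula $-\frac12\Delta y=|\nabla^2v|^2-3(1-y)$ thus reads
$$
-\tfrac12\Delta y=|T|^2-y^2+\div(yX).
$$
This is the first claim, since $T(X)=-\frac12\nabla y-yX$.

The Schouten tensor of $g$ is $-\frac12g$. That of $\bar g$ is therefore
$$
\bar P=-\tfrac12g+\nabla^2v+X\otimes X-\tfrac12|X|^2g=T+\tfrac y2g .
$$
With respect to $g$ it has trace $y$ and squared norm $|T|^2$. As the boundary is totally geodesic, the Chern--Gauss--Bonnet formula for $\bar g$ has no boundary term:
$$
8\pi^2\chi(M)=\int_{\bM}\Big(\tfrac14|\bar W|_{\bar g}^2+2(\tr_{\bar g}\bar P)^2-2|\bar P|_{\bar g}^2\Big)d\mathrm{vol}_{\bar g}.
$$
Rewriting the integrand in terms of $g$ gives \eqref{gb}.
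\end{proof}

The scalar curvature of $\bar g$ is $6V^2y$. The next lemma says that it is positive. It is the only place where $\kappa\ge0$ is used.

\begin{lemma}\label{lem:y}
We have $0<y\le1$ on $M$.
\end{lemma}
\begin{proof}
We deform $V$ to the eigenfunction used by Lee \cite{Lee95}.

\smallskip
\emph{Step 1: the deformation.} For $\epsilon\in[0,1]$ let
$$
L_\epsilon:=V^{-\epsilon}\circ\big(\Delta-\epsilon(3+\epsilon)\big)\circ V^\epsilon=\Delta+2\epsilon X\cdot\nabla-\epsilon^2y .
$$
By (L2), this is an isomorphism $C^{2,a}_\delta\to C^{0,a}_\delta$ for $0<\delta<3$. Let $q_\epsilon\in C^{2,a}_1$ solve $L_\epsilon q_\epsilon=\epsilon y$. It depends continuously on $\epsilon$, and $q_0=0$. Since $L_\epsilon(\kappa x^2)=-(2+4\epsilon)\kappa x^2+O(x^4)$, we have
$$
q_\epsilon+\frac{\epsilon\kappa x^2}{2+4\epsilon}\in C^{2,a}_\delta\qquad\text{for all }\delta<3 .
$$
The function $V^\epsilon(1+\epsilon q_\epsilon)$ is annihilated by $\Delta-\epsilon(3+\epsilon)$ and is positive near infinity. By the maximum principle it is positive everywhere.

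Put $v_0:=v$ and $v_\epsilon:=v+\epsilon^{-1}\log(1+\epsilon q_\epsilon)$ for $\epsilon>0$. Define $V_\epsilon$, $X_\epsilon$, $y_\epsilon$, $T_\epsilon$ from $v_\epsilon$ as above. Then $y_\epsilon$ is continuous on $[0,1]\times\bM$, and
\begin{equation}\label{yeps}
\Delta v_\epsilon=3+\epsilon y_\epsilon,\qquad y_\epsilon=\frac{\kappa x^2}{1+2\epsilon}+O(x^\delta)\quad(\delta<3).
\end{equation}
Formula \eqref{hess} holds for $v_\epsilon$, with $\tr T_\epsilon+y_\epsilon=\epsilon y_\epsilon$. Put
$$
\mathcal D_\epsilon:=\Delta+2(1+\epsilon)X_\epsilon\cdot\nabla+6+4\epsilon .
$$
Bochner's formula gives the first of the following identities, and \eqref{yeps} the second:
\begin{align}
\mathcal D_\epsilon y_\epsilon&=2y_\epsilon^2-2|T_\epsilon|^2,\label{Dy}\\
\mathcal D_\epsilon V_\epsilon^{-k}&=\big((k-2)(k-3-2\epsilon)+k(2+\epsilon-k)y_\epsilon\big)V_\epsilon^{-k}.\label{DV}
\end{align}

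\smallskip
\emph{Step 2: the case $\epsilon=1$.} By \eqref{Dy}, and \eqref{DV} with $k=2$, we have $\Delta(V_1^2y_1)=-2V_1^2|T_1|^2\le0$. The boundary value of $V_1^2y_1$ is $\kappa/3\ge0$. Hence $y_1\ge0$.

\smallskip
\emph{Step 3: a gap.} Suppose that $-\frac1{13}<\inf y_\epsilon<0$. By \eqref{yeps}, the lower limit of $V_\epsilon^{5/2}y_\epsilon$ at infinity is non-negative. So this function has a negative minimum in $M$. At that point, \eqref{DV} with $k=\frac52$ gives
$$
\mathcal D_\epsilon y_\epsilon\ \ge\ y_\epsilon V_\epsilon^{5/2}\,\mathcal D_\epsilon V_\epsilon^{-5/2}\ \ge\ |y_\epsilon|\big(\tfrac14-\tfrac54|y_\epsilon|\big)\ >\ 2y_\epsilon^2 .
$$
This contradicts \eqref{Dy}.

\smallskip
\emph{Step 4: conclusion.} The continuous function $\epsilon\mapsto\inf y_\epsilon$ is non-positive, vanishes at $\epsilon=1$ and omits $(-\frac1{13},0)$. It is therefore zero, and $0\le y\le1$. Now \eqref{Dy} gives $\Delta y+2X\cdot\nabla y\le0$. Since $y=1$ at a minimum point of $v$, the strong maximum principle gives $y>0$.
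\end{proof}

\section{The harmonic form}\label{sec:form}

By hypothesis, there is a smooth closed $1$-form $\alpha_0$ on $\bM$ equal to $d\tau$ in a collar of the boundary. The form $d\tau$ is divergence-free for $\gamma+x^2\gamma_2$, because $\kappa$ does not depend on $\tau$. Hence $\div\alpha_0\in x^5C^\infty(\bM)$. By (L1) there is $f=f_3x^3+O(x^4)$, smooth on $\bM$, such that
$$
\alpha:=\alpha_0+df\quad\text{satisfies}\quad d\alpha=0,\qquad\div\alpha=0 .
$$
The metric $g$ and the form $\alpha$ are real-analytic in harmonic coordinates. So the zero set of $\alpha$ has measure zero. All pointwise computations below take place on its complement.

Put $e:=\alpha/|\alpha|$ and $\vartheta:=V|\alpha|$. The distribution $e^\perp$ is integrable. Let $h:=g-e\otimes e$ be the metric of its leaves, $A:=\nabla e|_{e^\perp}$ their second fundamental form, and
$$
H:=\tr A=\div e,\qquad \hat A:=A-Hh .
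$$
For a symmetric tensor on $e^\perp$, the symbol $^\circ$ denotes the trace-free part with respect to $h$. We decompose along $e^\perp\oplus\R e$:
$$
\begin{gathered}
X=Z+\varphi e,\qquad -\nabla\log\vartheta=\xi+\eta e,\\
T=S+m\otimes e+e\otimes m+(s-y)\,e\otimes e .
\end{gathered}
$$
Here $Z,\xi,m\in e^\perp$, and $S$ is a symmetric tensor on $e^\perp$. With $z:=|Z|$ we have
\begin{equation}\label{simplex}
y+z^2+\varphi^2=1,\qquad \tr S=-s .
\end{equation}

\begin{lemma}\label{lem:rules}
Let $\nabla'$ and $\div'$ be the connection and the divergence of the leaves. Then
\begin{gather}
\nabla_ee=-Z-\xi,\qquad H=\varphi+\eta,\qquad \div'\hat A=0,\label{r1}\\
e(\varphi)=s-Z\cdot\xi,\qquad e(y)=-2(m\cdot Z+\varphi s),\label{r2}\\
\nabla'\varphi=m+AZ-\varphi Z,\qquad \nabla'Z=S+h-Z\otimes Z-\varphi A.\label{r3}
\end{gather}
\end{lemma}
\begin{proof}
We have $\nabla\log|\alpha|=-(Z+\xi)-(\varphi+\eta)e$. The equation $d\alpha=0$ gives $\nabla_ee=\nabla'\log|\alpha|$, and $\div\alpha=0$ gives $H=-e(\log|\alpha|)$. The last identity of \eqref{r1} is the contracted Codazzi equation in an Einstein manifold.

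Next, using $\nabla^2v=T+g-X\otimes X$,
$$
e(\varphi)=\nabla^2v(e,e)+X\cdot\nabla_ee=(s-y+1-\varphi^2)-z^2-Z\cdot\xi=s-Z\cdot\xi .
$$
The formula for $e(y)$ follows from \eqref{y}. Finally, on $e^\perp$ we have $\nabla'\varphi=\nabla^2v(e,\cdot)+AZ$ and $\nabla'Z=\nabla^2v-\varphi A$. This is \eqref{r3}.
\end{proof}

We also need the behaviour of these quantities at infinity. Write $\gamma_3^0:=\gamma_3(X_0,X_0)$.

\begin{lemma}\label{lem:asympt}
The function $\vartheta$ is smooth up to the boundary near $\partial M$, and
$$
\vartheta=1+\big(v_3-\tfrac12\gamma_3^0+X_0f_3\big)x^3+O(x^4),\qquad |\varphi|+|A|=O(x^2).
$$
Moreover $W(X,e,\nu,e)=-\frac32\gamma_3^0\,x^3+O(x^4)$.
\end{lemma}
\begin{proof}
By \eqref{exp} and \eqref{v},
\begin{align*}
x^{-2}|\alpha|^2&=1-\tfrac\kappa2x^2+(2X_0f_3-\gamma_3^0)x^3+O(x^4),\\
x^2V^2&=1+\tfrac\kappa2x^2+2v_3x^3+O(x^4).
\end{align*}
This gives the expansion of $\vartheta$. In the norm of $g$ we have $e=xX_0+O(x^2)$ and $X=(1+O(x^2))\nu+O(x^3)$. Hence $\varphi=O(x^2)$.

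The connection of $\bar g$ satisfies
\begin{equation}\label{barnabla}
\bar\nabla\alpha=\nabla\alpha+dv\otimes\alpha+\alpha\otimes dv-\alpha(X)g .
\end{equation}
Thus $\vartheta(A-\varphi h)$ is the restriction of $V\bar\nabla\alpha$ to $e^\perp$. The tensor $\bar\nabla\alpha$ is smooth on $\bM$, and it vanishes on $\partial M$ because $d\tau$ is parallel for $dx^2+\gamma$. So $|V\bar\nabla\alpha|_g=V^{-1}|\bar\nabla\alpha|_{\bar g}=O(x^2)$, and $|A|=O(x^2)$.

Regard $\gamma_2$ and $\gamma_3$ as endomorphisms by means of $\gamma$. The shape operator of the level sets of $x$ is $\mathsf S=I-x^2\gamma_2-\frac32x^3\gamma_3+O(x^4)$. By the Riccati equation, the endomorphism corresponding to $W(\nu,\cdot,\nu,\cdot)$ is
$$
I+x\partial_x\mathsf S-\mathsf S^2=-\tfrac32x^3\gamma_3+O(x^4).
$$
By conformal invariance $|W|=O(x^2)$. The last claim now follows from the expansions of $X$ and $e$.
\end{proof}

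\section{The divergence identity}\label{sec:div}

Complete $e_0=e$ to a local orthonormal frame, and let the indices $i,j,k,l$ run from $1$ to $3$. The electric and magnetic parts of the Weyl tensor are defined by
$$
W_{i0j0}=E_{ij},\qquad W_{i0jk}=B_{il}\,\varepsilon_{ljk}.
$$
They are symmetric trace-free tensors on $e^\perp$, and
\begin{equation}\label{EB}
|W|^2=8\big(|E|^2+|B|^2\big).
\end{equation}
Let $J$ be the vector product with $Z$ in $e^\perp$, that is $J_{lk}=\varepsilon_{ljk}Z_j$. Put
$$
\begin{gathered}
C:=\tfrac12(JA-AJ),\qquad D:=S^\circ-\varphi A^\circ,\\
\mathcal F:=|A|^2-H^2+2|\xi|^2+2\eta^2 .
\end{gathered}
$$
The tensors $B$ and $C$ both change sign with the orientation of the frame. The expressions below are therefore globally defined.

\begin{lemma}\label{lem:div}
The vector fields
$$
\begin{gathered}
U_1:=\vartheta E(X),\qquad U_2:=\vartheta\nabla\vartheta,\qquad U_3:=\vartheta^2T(X)+y\vartheta\nabla\vartheta+2\vartheta^2y\varphi e,\\
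U_4:=\vartheta^2\varphi\hat AZ,\qquad U_5:=\vartheta^2\varphi^3e
\end{gathered}
$$
satisfy
\begin{align*}
\vartheta^{-1}\div U_1&=\langle E,D\rangle+\langle B,C\rangle,\\
\vartheta^{-2}\div U_2&=\mathcal F,\\
\vartheta^{-2}\div U_3&=|S^\circ|^2+\tfrac43s^2+2|m|^2+y\mathcal F-4\varphi(m\cdot Z+\varphi s)+2y\varphi^2,\\
\vartheta^{-2}\div U_4&=\varphi\langle S^\circ,A^\circ\rangle+\tfrac23\varphi Hs-2\varphi H-\varphi^2(|A|^2-H^2)\\
&\quad+\hat A(Z,\,m+AZ-\varphi Z-\varphi\xi),\\
\vartheta^{-2}\div U_5&=3\varphi^2(s-Z\cdot\xi)+\varphi^3(\varphi-\eta).
\end{align*}
\end{lemma}
\begin{proof}
\emph{The field $U_1$.} We have $E(X)_a=W_{abcd}e^bX^ce^d$ and $\nabla_ae_b=A_{ab}-e_a(Z+\xi)_b$. Since $W$ is divergence-free,
$$
\div\big(E(X)\big)=\langle E,\nabla^2v\rangle+E(Z+\xi,Z)+W_{abcd}e^bX^cA^{ad}.
$$
As $E$ is trace-free, $\langle E,\nabla^2v\rangle+E(Z,Z)=\langle E,S^\circ\rangle$. In the last term, the component $\varphi e$ of $X$ contributes $-\varphi\langle E,A^\circ\rangle$. The component $Z$ contributes $B_{il}\varepsilon_{ljk}Z_jA_{ik}=\langle B,C\rangle$. The remaining term $E(\xi,Z)$ is cancelled by the derivative of $\vartheta$.

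\smallskip
\emph{The field $U_2$.} By \eqref{r1},
$$
\frac{|\nabla\alpha|^2}{|\alpha|^2}=|A|^2+2|Z+\xi|^2+H^2,\qquad\big|\nabla\log|\alpha|\big|^2=|Z+\xi|^2+H^2 .
$$
Bochner's formula $\frac12\Delta|\alpha|^2=|\nabla\alpha|^2-3|\alpha|^2$ then gives $\Delta\log|\alpha|=|A|^2-H^2-3$. Hence $\Delta\log\vartheta=|A|^2-H^2$, which is equivalent to the claim.

\smallskip
\emph{The fields $U_3$ and $U_5$.} By lemma \ref{lem:gb}, the previous formula and \eqref{y},
\begin{align*}
\vartheta^{-2}\div\big(\vartheta^2T(X)+y\vartheta\nabla\vartheta\big)&=|T|^2-y^2+y\mathcal F+\big(2T(X)+\nabla y\big)\cdot\nabla\log\vartheta\\
&=|T|^2-y^2+y\mathcal F+2y(Z\cdot\xi+\varphi\eta).
\end{align*}
For any function $\psi$, the relation $H-2\eta=\varphi-\eta$ gives
$$
\vartheta^{-2}\div(\vartheta^2\psi e)=e(\psi)+\psi(\varphi-\eta).
$$
With $\psi=\varphi^3$ and \eqref{r2}, this is the formula for $U_5$. With $\psi=2y\varphi$, the right-hand side is
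$$
2y(s-Z\cdot\xi)-4\varphi(m\cdot Z+\varphi s)+2y\varphi(\varphi-\eta).
$$
The formula for $U_3$ follows by addition, since
$$
|T|^2-y^2+2ys=|S|^2+2|m|^2+s^2=|S^\circ|^2+2|m|^2+\tfrac43s^2 .
$$

\smallskip
\emph{The field $U_4$.} A field $Y$ tangent to the leaves satisfies $\div Y=\div'Y+(Z+\xi)\cdot Y$. By \eqref{r1} and \eqref{r3},
\begin{align*}
\vartheta^{-2}\div U_4&=-2\varphi\hat A(Z,\xi)+\hat A(Z,m+AZ-\varphi Z)\\
&\quad+\varphi\langle\hat A,S+h-Z\otimes Z-\varphi A\rangle+\varphi\hat A(Z,Z+\xi).
\end{align*}
It remains to insert $\tr\hat A=-2H$, $\langle\hat A,A\rangle=|A|^2-H^2$ and $\langle\hat A,S\rangle=\langle A^\circ,S^\circ\rangle+\frac23Hs$.
\end{proof}

We now put
$$
U:=2U_1+2U_2+U_3+T(X)-2U_4+2U_5 .
$$
The first four terms are chosen so that their fluxes at infinity cancel. The field $U_4$ allows all the terms containing $S^\circ$, on which we have no bound, to be absorbed in a square. The field $U_5$ is needed for the positivity of the remainder when $\varphi$ is not small.

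We have $|S^\circ|^2-2\varphi\langle S^\circ,A^\circ\rangle=|D|^2-\varphi^2|A^\circ|^2$, as well as $|A^\circ|^2=|A|^2-H^2+\frac23H^2$ and $2+y+\varphi^2=3-z^2$. Lemmas \ref{lem:gb} and \ref{lem:div} therefore give
\begin{equation}\label{divU}
\div U=|T|^2-y^2+2\vartheta\big(\langle E,D\rangle+\langle B,C\rangle\big)+\vartheta^2\big(|D|^2+|C|^2+Q\big),
\end{equation}
where
\begin{equation}\label{Q}
\begin{aligned}
Q:={}&(3-z^2)(|A|^2-H^2)-|C|^2-2\hat A(Z,AZ-\varphi Z)\\
&+2(2+y)\eta^2+4\varphi H+2y\varphi^2-\tfrac23\varphi^2H^2+2\varphi^3(\varphi-\eta)\\
&+\Big[2|m|^2-2m\cdot(\hat AZ+2\varphi Z)\Big]+\Big[\tfrac43s^2-\tfrac43\varphi s\big(H-\tfrac32\varphi\big)\Big]\\
&+\Big[2(2+y)|\xi|^2+2\varphi\,\xi\cdot(\hat AZ-3\varphi Z)\Big].
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:id}
We have
$$
4\pi^2\chi(M)=\lim_{x_0\to0}\int_{\{x\ge x_0\}}\Big(|E+\vartheta D|^2+|B+\vartheta C|^2+\vartheta^2Q\Big).
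$$
\end{proposition}
\begin{proof}
By \eqref{EB} and \eqref{divU}, the integrand equals $\frac18|W|^2-|T|^2+y^2+\div U$ almost everywhere. In view of \eqref{gb}, we must show that $\int_{\{x\ge x_0\}}\div U\to0$.

The zeros of $\alpha$ do not contribute. Indeed, regard $\nabla\alpha$ as a smooth coefficient, and recall that $A=|\alpha|^{-1}\nabla\alpha|_{e^\perp}$. Each term of $U$ is then either smooth, or of the form $\Phi(p,\alpha(p))$, where $\Phi$ is smooth off the zero section and positively homogeneous of degree $1$ or $2$ in its second argument. So $U$ is locally Lipschitz on $M$, and the divergence theorem applies.

Near infinity, \eqref{y} and lemma \ref{lem:asympt} give
\begin{align*}
U_1\cdot\nu&=-\tfrac32\gamma_3^0\,x^3+O(x^4),\\
U_2\cdot\nu&=\big(-3v_3+\tfrac32\gamma_3^0-3X_0f_3\big)x^3+O(x^4),\\
T(X)\cdot\nu&=\tfrac12x\partial_xy-y\,X\cdot\nu=3v_3x^3+O(x^4),\\
U_3\cdot\nu&=3v_3x^3+O(x^4),
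\end{align*}
while $|U_4|+|U_5|=O(x^4)$. Hence $U\cdot\nu=-6(X_0f_3)x^3+O(x^4)$. The volume form of a level set of $x$ is $x^{-3}(1+O(x^2))\,d\mathrm{vol}_\gamma$. So the flux of $U$ tends to $-6\int_{\partial M}X_0f_3$. This is zero because $X_0$ is divergence-free.
\end{proof}

\section{Positivity of the remainder}\label{sec:pos}

This section is algebraic. It uses only the relations $H=\varphi+\eta$ and $y+z^2+\varphi^2=1$, and the inequality $y>0$ of lemma \ref{lem:y}.

\begin{proposition}\label{prop:pos}
We have $Q\ge0$. At a point where $Q=0$, the quantities $A$, $\xi$, $\eta$ and $\varphi$ all vanish.
\end{proposition}
\begin{proof}
\emph{Step 1: elimination of $m$, $s$ and $\xi$.} Completing squares, we bound the three brackets of \eqref{Q} from below by, respectively,
$$
-\tfrac12|\hat AZ+2\varphi Z|^2,\qquad-\tfrac13\varphi^2\big(H-\tfrac32\varphi\big)^2,\qquad 2y|\xi|^2-\tfrac14\varphi^2|\hat AZ-3\varphi Z|^2 .
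$$

\smallskip
\emph{Step 2: decomposition of $A$.} Choose the frame so that $Z=ze_3$. Let $A_*$ be the trace-free part of the block $(A_{ij})_{i,j\le2}$, and put
$$
q:=A_{13}e_1+A_{23}e_2,\qquad b:=\hat A_{33}=-A_{11}-A_{22}.
$$
Then $A_{33}=b+H$, and
$$
\begin{gathered}
|A|^2-H^2=|A_*|^2+2|q|^2+\tfrac32b^2+2bH,\qquad |C|^2=z^2\big(|A_*|^2+\tfrac12|q|^2\big),\\
\hat AZ=z(q+be_3),\qquad AZ=z\big(q+(b+H)e_3\big).
\end{gathered}
$$
Substituting in \eqref{Q} and using step 1, we get
\begin{equation}\label{Qlow}
Q\ge2y|\xi|^2+(3-2z^2)|A_*|^2+\big(6-5z^2-\tfrac14\varphi^2z^2\big)|q|^2+Q_0 .
\end{equation}
Here, with $P:=\frac92b^2+6bH+4\varphi H+4\eta^2$,
\begin{align*}
Q_0:={}&P-z^2\big(4b^2+4bH+2\varphi^2\big)+y\big(2\eta^2+2\varphi^2\big)\\
&+\varphi^2\Big(2\varphi(\varphi-\eta)-\tfrac23H^2-\tfrac13\big(H-\tfrac32\varphi\big)^2\Big)-\tfrac14\varphi^2z^2(b-3\varphi)^2 .
\end{align*}
The coefficients of $|A_*|^2$ and $|q|^2$ in \eqref{Qlow} are positive, since $z^2+\varphi^2\le1$.

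\smallskip
\emph{Step 3: the scalar part.} Write $P=(z^2+y+\varphi^2)P$ and use $\eta=H-\varphi$. This gives
$$
Q_0=z^2G_1+yG_2+\varphi^2G_3-\tfrac14\varphi^2z^2(b-3\varphi)^2,
$$
where
\begin{align*}
G_1&=\tfrac12(b+2H)^2+2\eta^2,\\
G_2&=\tfrac12(3b+2H)^2+4\eta^2+4\varphi^2,\\
G_3&=\tfrac12(3b+2H)^2+\big(H-\tfrac52\varphi\big)^2+\varphi^2 .
\end{align*}
Now $b-3\varphi=\ell_1+\ell_3$, with
$$
\ell_1:=-(b+2H),\qquad \ell_3:=\tfrac23(3b+2H)+\tfrac23\big(H-\tfrac52\varphi\big)-\tfrac43\varphi .
$$
Clearly $\ell_1^2\le2G_1$. The Cauchy--Schwarz inequality gives $\ell_3^2\le\big(\frac89+\frac49+\frac{16}9\big)G_3\le4G_3$. A second application gives
$$
\varphi^2z^2(\ell_1+\ell_3)^2\le(\varphi^2+z^2)\big(z^2\ell_1^2+\varphi^2\ell_3^2\big)\le4\big(z^2G_1+\varphi^2G_3\big).
$$
Hence $Q_0\ge yG_2\ge0$, and $Q\ge0$.

If $Q=0$, then $\xi$, $A_*$, $q$ and $G_2$ vanish by \eqref{Qlow}. The equation $G_2=0$ gives $\eta=\varphi=0$, hence $H=0$, and then $b=0$. Thus $A=0$.
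\end{proof}

\section{Extension and uniqueness}\label{sec:rigid}

\begin{proof}[Proof of theorem \ref{thm:ext}]
Propositions \ref{prop:id} and \ref{prop:pos} give $\chi(M)\ge0$.

\smallskip
\emph{\textup{(i)} implies \textup{(iii)}.} If $\chi(M)=0$, then $Q=0$ wherever $\alpha\ne0$. On that set $A$, $\xi$, $\eta$ and $\varphi$ vanish. By \eqref{r1} and continuity, we get on all of $M$
\begin{equation}\label{par}
\alpha(X)=0,\qquad\nabla\alpha=-dv\otimes\alpha-\alpha\otimes dv .
\end{equation}
By \eqref{barnabla}, $\alpha$ is parallel for $\bar g$. Its $\bar g$-dual is the field $K:=V^2\alpha^\sharp$, where $\sharp$ refers to $g$. This field is smooth on $\bM$, has no zeros, and equals $X_0$ on the boundary. By \eqref{par}, $\nabla(V^2\alpha)$ is skew-symmetric, so $K$ is a Killing field of $g$. It is hypersurface-orthogonal because $\alpha$ is closed.

\smallskip
\emph{\textup{(ii)} implies \textup{(i)}.} Let $K$ be a Killing field extending $X_0$. The form $\mathcal L_K\alpha=d(\alpha(K))$ is divergence-free. So $\alpha(K)$ is a harmonic function with boundary value $1$, and it is identically $1$. Thus $K$ has no zeros on $\bM$. Being tangent to the boundary, it defines a continuous field without zeros on the double of $\bM$. The Euler characteristic of the double is $2\chi(M)$, so $\chi(M)=0$.

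\smallskip
Finally, (iii) obviously implies (ii).
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:static}]
Here $\bM=S^1\times B^3$, so $\chi(M)=0$ and $H_1(\partial M;\mathbb Z)\to H_1(\bM;\mathbb Z)$ is an isomorphism. Let $\alpha$ and $K$ be as above, for $X_0=\partial_\tau$. The periods of $\alpha$ lie in $\beta\mathbb Z$. Hence $\tau$ extends to a map $\bM\to\R/\beta\mathbb Z$ with differential $\alpha$, and $K(\tau)=1$. The time-$\beta$ flow of $K$ is an isometry of $\bar g$ which fixes the boundary pointwise, so it is the identity. The flow therefore identifies $M$ with $S^1\times\{\tau=0\}$, and $g=V^2d\tau^2+\hat g$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:toral}]
A toral black hole has $\chi=0$. Conversely, we assume that $\chi(M)\le0$ and show that $g$ is a toral black hole.

\smallskip
\emph{Step 1: topology.} We use the following theorem of Cai and Galloway \cite{CaG}: if the conformal infinity of a Poincar\'e--Einstein manifold contains a scalar-flat metric, then $\pi_1(\partial M)\to\pi_1(\bM)$ is onto. It follows that $\bM$ is orientable, that $H^1(\bM;\R)\to H^1(T^3;\R)$ is injective, and that $b_3(M)=\dim H_1(\bM,\partial M;\R)=0$. In the exact sequence
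$$
H_3(\bM,\partial M;\R)\to H_2(T^3;\R)\to H_2(\bM;\R)
$$
the first space has dimension $b_1(M)$. Hence $b_2\ge3-b_1$, and
$$
0\ge\chi(M)=1-b_1+b_2\ge4-2b_1 .
$$
So $b_1\ge2$. The flat torus therefore carries two orthonormal parallel $1$-forms whose classes extend to $\bM$.

\smallskip
\emph{Step 2: splitting.} By theorem \ref{thm:ext}, $\chi(M)=0$. The function $v$ depends only on $\gamma$. So the harmonic extensions $\alpha_1,\alpha_2$ of these two forms satisfy \eqref{par} with the same $v$. They are parallel for $\bar g$, hence orthonormal for $\bar g$. Their $\bar g$-duals $K_1,K_2$ are complete commuting Killing fields which preserve $V$.

On the universal cover $\tilde M$, write $\alpha_i=dw_i$ and put $\Sigma:=\{w_1=w_2=0\}$. The flows of $K_1$ and $K_2$ give
$$
\tilde M=\Sigma\times\R^2,\qquad g=g_\Sigma+V^2(dw_1^2+dw_2^2).
$$
Here $\Sigma$ is a complete connected surface and $V$ is a function on $\Sigma$. Since $V$ tends to infinity at $\partial M$, it attains its minimum $r_h>0$ at some point $o\in\Sigma$.

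\smallskip
\emph{Step 3: the surface.} This is the usual Birkhoff argument. The Einstein equations along $\Sigma$ show that $\nabla^2_\Sigma V=\mu g_\Sigma$ for a function $\mu$. The equations along $\R^2$ read $2\mu V+|\nabla V|^2=3V^2$. Together they imply that $V|\nabla V|^2-V^3$ is constant. Evaluating at $o$, we find
$$
|\nabla V|^2=F(V),\qquad\mu=\tfrac12F'(V)>0,
$$
with $F$ as in \eqref{bh}.

Along every unit speed geodesic issuing from $o$, the function $V$ equals the solution $r(t)$ of $\ddot r=\frac12F'(r)$ with $r(0)=r_h$, $\dot r(0)=0$. For $t>0$ we have $\dot r=\sqrt{F(r)}=|\nabla V|>0$. So these geodesics are gradient lines of $V$, and they do not meet again. The level curves of $V$ have curvature $\ddot r/\dot r$. Hence polar coordinates at $o$ are global, and
$$
g_\Sigma=dt^2+\Big(\frac{\dot r(t)}{\ddot r(0)}\Big)^2d\theta^2=\frac{dr^2}F+F\,d\tau^2,\qquad\tau=\frac{2\theta}{3r_h}.
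$$
Thus $\tilde M$ is the manifold \eqref{bh}.

\smallskip
\emph{Step 4: the quotient.} The deck transformations preserve $V$, $\alpha_1$, $\alpha_2$ and the orientation. They are therefore translations of $(\tau,w_1,w_2)$. They act freely and properly on $\{o\}\times\R^2$, and the quotient is the compact set $\{V=r_h\}\subset M$. So they project isomorphically onto a lattice of $\R^2$, and $(M,g)$ is a toral black hole.
\end{proof}

\section{Remarks}\label{sec:remarks}

\begin{remark}[Lorentzian signature]
Consider a conformally compact static vacuum space-time of dimension $3+1$, with negative cosmological constant and conformal boundary $\R\times T^2$ with a flat product metric. Suppose that it has no horizon, or a single non-degenerate toroidal horizon. Its Wick rotation, with a suitable period, is a filling of a flat three-torus with $\chi=0$. By theorem \ref{thm:toral} it is a toral black hole. For these space-times, the symmetry on which the uniqueness statement \cite[Th.~3.8]{ACD} relies is thus available without \cite[Th.~5.4]{An2}, and without the convexity condition of \cite{GSW}.
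\end{remark}

\begin{remark}[The hypotheses]
Proposition \ref{prop:id} holds whatever the sign of $\kappa$. Our proof that $Q\ge0$ needs $|X|\le1$, and by \eqref{y} this forces $\kappa\ge0$. The curvature hypothesis concerns the representative for which $X_0$ is parallel. It is therefore stronger than that of \cite[Th.~1.1]{ACD}, where warped products of non-negative scalar curvature are allowed. The argument is specific to dimension four, because \eqref{gb} is our only upper bound on the Weyl tensor.
\end{remark}

\begin{remark}[The round case]
On $\R^2\times S^2$ the boundary circle is contractible, so the class of $d\tau$ does not extend and theorem \ref{thm:ext} does not apply. We do not know whether every Poincar\'e--Einstein metric on $\R^2\times S^2$ with round conformal infinity $S^1\times S^2$ is a Schwarzschild--anti-de Sitter metric. This part of the question raised in \cite{De} remains open.
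\end{remark}

\end{document}
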